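\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathbb B}
\newcommand{\dbar}{\overline\partial}
\newcommand{\Om}{\Omega}
\newcommand{\la}{\lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\var}{\varphi}
\newcommand{\yh}{\frac12}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Mc}{\mathcal M}
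\newcommand{\Nc}{\mathcal N}
\newcommand{\Rc}{\mathcal R}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Zc}{\mathcal Z}
\newcommand{\Ss}{\mathscr S}
\newcommand{\Bs}{\mathscr B}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}

\title[$\yh$ estimates for $\dbar$ with rough boundary]{Sobolev and H\"older $\yh$ estimates for $\dbar$ equations on strictly pseudoconvex domains: the sharp boundary regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On strictly pseudoconvex domains with piecewise $C^{1,1}$ boundary we construct a $\dbar$ solution operator that gains exactly $\yh$ derivative in $H^{s,p}$ and in $\Lambda^s$, for all $s\in\R$ and $1<p<\infty$. For $1<p\le2$ the same gain holds when the boundary is only Lipschitz. For $p>2$ and for $\Lambda^s$ it can fail when the boundary is $C^{1,\alpha}$ for every $\alpha<1$. As part of the proof we extend H\"ormander's $L^2$ estimate to $L^p$, $1<p\le2$, on all pseudoconvex domains.
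\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We write $X^{s,p}$ for the fractional Sobolev space $H^{s,p}$ when $1<p<\infty$, and for the H\"older--Zygmund space $\Lambda^s$ when $p=\infty$. The classes of domains below are described in Definition~\ref{def:dom}. Our main theorem is as follows.

\begin{thm}\label{thm:main}
Let $\Om\subset\C^n$ be a bounded strictly pseudoconvex domain with piecewise $C^{1,1}$ boundary. There are linear operators $\Hc_q:\Ss'_{(0,q)}(\Om)\to\Ss'_{(0,q-1)}(\Om)$, $1\le q\le n$, with $\Hc_{n+1}=0$, such that $\var=\dbar\Hc_q\var+\Hc_{q+1}\dbar\var$, and for all $s\in\R$ and $1<p\le\infty$,
\begin{equation}\label{eq:main}
\|\Hc_q\var\|_{X^{s+\yh,p}(\Om)}\le C_{s,p}\Big(\|\var\|_{X^{s,p}(\Om)}+\|\dbar\var\|_{X^{s-\yh,p}(\Om)}\Big).
\end{equation}
If the boundary is $C^{1,1}$, the last term can be omitted.

In particular, for every $\dbar$-closed $(0,q)$ form $\var\in X^{s,p}(\Om)$, the form $u=\Hc_q\var$ solves $\dbar u=\var$ and lies in $X^{s+\yh,p}(\Om)$. If $\var$ is $\dbar$-closed and bounded, then $u\in C^{\yh}(\overline\Om)$.
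\end{thm}

Below $C^{1,1}$ the answer depends on $p$, and the next two theorems determine it.

\begin{thm}\label{thm:lip}
Let $\Om\subset\C^n$ be a bounded strictly pseudoconvex domain with Lipschitz boundary. Let $s\in\R$, $1<p\le2$ and $q\ge1$. For every $\dbar$-closed $(0,q)$ form $\var\in H^{s,p}(\Om)$ there is a solution of $\dbar u=\var$ with $\|u\|_{H^{s+\yh,p}(\Om)}\le C_{s,p}\|\var\|_{H^{s,p}(\Om)}$.
\end{thm}

\begin{thm}\label{thm:ex}
Let $n\ge2$, and let $\mu:[0,\infty)\to[0,\infty)$ be nondecreasing with $\mu(t)/t\to\infty$ as $t\to0$. There is a bounded domain $\Om\subset\C^n$ with a strictly plurisubharmonic $C^1$ defining function, which is smooth except at one point and whose gradient has modulus of continuity $O(\mu)$, with the following property. For every $s\in\R$ and $2<p\le\infty$ there is a $\dbar$-closed $(0,1)$ form $\var\in X^{s,p}(\Om)$ for which $\dbar u=\var$ has no solution in $X^{s+\yh,p}(\Om)$.
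\end{thm}

For instance the boundary in Theorem~\ref{thm:ex} can be $C^{1,\alpha}$ for all $\alpha<1$. Thus neither the class $C^{1,1}$ in Theorem~\ref{thm:main} nor the bound $p\le2$ in Theorem~\ref{thm:lip} can be relaxed. Theorem~\ref{thm:lip} rests on the following extension of H\"ormander's estimate, which is the case $p=2$.

\begin{thm}\label{thm:Lp}
Let $D\subset\C^n$ be a pseudoconvex open set, $1<p\le2$ and $q\ge1$. Let $\psi$ be plurisubharmonic on $D$ with $i\partial\dbar\psi\ge\tau\, i\partial\dbar|z|^2$, where $\tau>0$ is continuous. For every $\dbar$-closed $(0,q)$ form $\var$ there is a solution of $\dbar u=\var$ with
\[
\int_D|u|^p\tau^{1-\frac p2}e^{-\psi}\,dV\le C_p\int_D|\var|^p\tau^{1-p}e^{-\psi}\,dV,
\]
provided the right-hand side is finite. Here $C_p$ depends only on $p$. In particular, taking $\psi=|z|^2$, one can solve $\dbar$ with $L^p$ estimates on every bounded pseudoconvex domain.
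\end{thm}

The gain of $\yh$ derivative was first obtained from the $\dbar$-Neumann problem on smooth domains, by Kohn \cite{Koh63} in $H^{s,2}$, and by Greiner--Stein \cite{GS77} and Chang \cite{Cha89} in $L^p$ Sobolev and H\"older spaces. Michel and Shaw \cite{MS98} proved the estimate $L^2\to H^{\yh,2}$ on piecewise smooth strictly pseudoconvex domains and indicated its extension to Lipschitz boundaries. This corresponds to $s=0$, $p=2$ in Theorem~\ref{thm:lip}.

With integral formulas, Henkin and Romanov \cite{HR71} proved the estimate $L^\infty\to C^\yh$ for $(0,1)$ forms. For $C^2$ boundaries, Gong \cite{Gon19} obtained $\Lambda^s\to\Lambda^{s+\yh}$ when $s>1$. Shi and Yao \cite{SY1}, whose paper is our starting point, obtained $H^{s,p}\to H^{s+\yh,p}$ when $s>\frac1p$ and $\Lambda^s\to\Lambda^{s+\yh}$ when $s>0$. They reached negative $s$ on smoother domains in \cite{SY2}. Gong and Lanzani \cite{GL21} treated $\Lambda^s$, $s>1$, on strongly $\C$-linearly convex $C^{1,1}$ domains.

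The closest earlier result is due to Yao \cite{Yao}. It gives homotopy operators with the $\yh$ gain for all $s$ and $p$ on $C^{1,1}$ domains that are locally strongly $\C$-linearly convexifiable, a class that contains the $C^2$ strictly pseudoconvex domains. All these integral formulas use a holomorphic support function. A strictly pseudoconvex $C^{1,1}$ domain need not have one (Remark~\ref{rem:dom}), so Theorem~\ref{thm:main} covers new domains even when there are no corners.

On transversal intersections of smooth strictly pseudoconvex domains, Range and Siu \cite{RS73} proved the estimate $L^\infty\to C^{\yh-\ve}$. Higher order versions, also with a loss, are in \cite{MP90,Pet91}. Whether $L^\infty\to C^\yh$ holds there is recorded as an open problem in \cite[Section 1.2]{Yao}. Theorem~\ref{thm:main} answers it affirmatively in every degree.

For $n=1$, weighted $L^p$ estimates with $1<p\le2$, and their failure for $p>2$, are due to Forn\ae ss and Sibony \cite{FS91}; see also \cite{Ber92}. For counterexamples with $p>2$ on weakly pseudoconvex domains see \cite{FS91,Ber93,Du26}. We know of no earlier proof of Theorem~\ref{thm:Lp} for $n\ge2$ and $p<2$. We do not decide whether the last term in \eqref{eq:main} is needed for non-closed forms on domains with corners, or whether the solution in Theorem~\ref{thm:lip} can be chosen linearly when $p<2$.

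The paper is arranged as follows. Section~\ref{sec:sp} contains the definitions and two lemmas which reduce estimates in $X^{s,p}$ to weighted $L^p$ estimates at one dyadic scale. In Section~\ref{sec:wt} we replace support functions by weights in the sense of Berndtsson and Andersson \cite{BA82,And03}, which we build from Skoda's division theorem. That theorem was used to construct kernels on weakly pseudoconvex domains in \cite{Ran90,MS99}. In Section~\ref{sec:ker} we estimate the resulting kernel. At a corner the integral of its absolute value has a logarithmic divergence. We remove it by an integration by parts, an idea that goes back to Henkin's estimate on polyhedra \cite{Hen71}; the new point is to do so uniformly as the complex normals become dependent. Section~\ref{sec:Lp} proves Theorem~\ref{thm:Lp} by a complex analogue of the Bochner technique for the $p$-Laplacian. Theorems~\ref{thm:main} and~\ref{thm:lip} are proved in Section~\ref{sec:pf}. There we use the commutator of $\dbar$ with an extension operator, as in \cite{Pet91,Gon19,SY1}, and the parametrix argument of \cite{Yao}. Section~\ref{sec:ex} proves Theorem~\ref{thm:ex}.

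We assume $n\ge2$. We write $x\lesssim y$ if $x\le Cy$ for a constant $C$ independent of the variables in question, and $x\approx y$ if also $y\lesssim x$. We set $\br x=(1+|x|^2)^{1/2}$, and $p'$ is the exponent conjugate to $p$. The forms $d\bar z_J$ are orthonormal, and $\vartheta$ is the formal adjoint of $\dbar$. We denote by $\Nc$ the convolution with the fundamental solution of $\dbar\vartheta+\vartheta\dbar=-\frac14\Delta$.

\section{Domains and Function Spaces}\label{sec:sp}

A continuous function $\rho$ is \emph{strictly plurisubharmonic} if $\rho-c|z|^2$ is plurisubharmonic for some $c>0$. We write $\delta(z)=\dist(z,b\Om)$.

\begin{defn}\label{def:dom}
A bounded Lipschitz domain $\Om\subset\C^n$ is \emph{strictly pseudoconvex} if each boundary point has a neighborhood $U$ and a strictly plurisubharmonic function $\rho$ on $U$ such that $\Om\cap U=\{\rho<0\}$ and $|\rho|\approx\delta$ on $U$. It has \emph{$C^{1,1}$ boundary} if $\rho$ can be taken in $C^{1,1}$. It has \emph{piecewise $C^{1,1}$ boundary} if $\rho$ can be taken to be the maximum of finitely many strictly plurisubharmonic $C^{1,1}$ functions.
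\end{defn}

\begin{rem}\label{rem:dom}
(i) Let $r=f(z',\RE z_n)-\IM z_n$ with $f\in C^{1,1}$. Suppose that the Levi form of $r$ on the complex tangent space is bounded below by a positive constant almost everywhere. Then $e^{Ar}-1$ is locally strictly plurisubharmonic for large $A$. So for $C^{1,1}$ boundaries our definition is the usual Levi condition, and it includes the domains of \cite{Yao}.

(ii) A domain which is a finite intersection of strictly pseudoconvex $C^{1,1}$ domains has piecewise $C^{1,1}$ boundary if, at each boundary point, the normals of the pieces through that point lie in an open half-space. Indeed, the maximum of their defining functions then decreases at a definite rate in some direction. This covers all transversal intersections.

(iii) Let $\gamma_0$ be the $\frac{2\pi}3$-periodic function equal to $\cos2t$ for $|t|\le\frac\pi3$. Then $\gamma_0''+4\gamma_0\ge0$ as a distribution. Mollifying and adding a small constant gives a smooth $\gamma$ with $\gamma''+4\gamma>0$ and $\gamma(\frac\pi3)<0$. Near $0$ the domain $\IM z_2>|z_1|^2\gamma(\arg z_1)$ is strictly pseudoconvex and $C^{1,1}$. A smooth complex curve through $0$ that avoids it would have the form $z_2=bz_1^2+O(z_1^3)$ with $\IM(be^{2it})\le\gamma(t)$. Averaging over $t$ and $t\pm\frac{2\pi}3$ gives $\gamma\ge0$, so no such curve exists. This is a $C^{1,1}$ version of the Kohn--Nirenberg phenomenon.
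\end{rem}

Let $(\Delta_k)_{k\ge0}$ be the usual Littlewood--Paley operators on $\C^n=\R^{2n}$, with $\Delta_k$ localized to frequencies $|\xi|\le2^{k+1}$. Let $\Mc$ be the Hardy--Littlewood maximal operator. We use the norms (see \cite{Tri83})
\[
\|f\|_{H^{s,p}}=\Big\|\Big(\sum_k2^{2ks}|\Delta_kf|^2\Big)^\yh\Big\|_{L^p},\qquad
\|f\|_{\Lambda^s}=\sup_k2^{ks}\|\Delta_kf\|_{L^\infty}.
\]
The spaces $\Ss'(\Om)$ and $X^{s,p}(\Om)$ are defined by restriction, the latter with the quotient norm, which we abbreviate to $\|\cdot\|_{s,p}$. We have $L^\infty(\Om)\subset\Lambda^0(\Om)$ and $\Lambda^\yh(\Om)=C^\yh(\overline\Om)$.

We need two facts from Rychkov \cite[Theorem 4.1]{Ryc99}; see also \cite[Section 3]{SY1}. First, a bounded Lipschitz domain has a linear extension operator $\Ec$ on $\Ss'(\Om)$ which is bounded $X^{s,p}(\Om)\to X^{s,p}(\C^n)$ for all $s,p$. We may assume that all $\Ec f$ are supported in a fixed ball.

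Second, let $\omega$ be the region above the graph of a Lipschitz function on $\R^{2n-1}$. There is a closed convex set $\Gamma$ (a cone with its tip cut off) such that
\begin{equation}\label{eq:cone}
x+ty\in\omega,\qquad \dist(x+ty,b\omega)\ge c_\omega(\dist(x,b\omega)+t)\qquad(x\in\omega,\ y\in\Gamma,\ t>0),
\end{equation}
and there are Schwartz functions $\phi_k,\psi_k$, $k\ge0$, supported in $-2^{-k}\Gamma$, with the following properties. All moments of $\phi_1$ and $\psi_1$ vanish. For $k\ge1$ we have $\phi_k(x)=2^{2n(k-1)}\phi_1(2^{k-1}x)$, and likewise for $\psi_k$. Finally
\begin{equation}\label{eq:calderon}
f=\sum_{k\ge0}\psi_k*\phi_k*f,\qquad f\in\Ss'(\C^n).
\end{equation}
By \eqref{eq:cone}, the values of $\phi_k*f$ and $\psi_k*f$ on $\omega$ depend only on $f|_\omega$.

For the rest of this section, $\B$ is a ball centered on $b\Om$ such that $\Om\cap4\B=\omega\cap4\B$. On $\B$ the distances to $b\Om$ and $b\omega$ agree, and on $\omega$ we write $\delta$ for the latter. Put
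\[
\kappa_k=1+2^k\delta,\qquad \omega_k=\{x\in\omega:2^k\delta(x)\ge c_\omega\}.
\]

\begin{lemma}\label{lem:syn}
Let $s\in\R$ and $1<p\le\infty$. If each $u_k$ vanishes outside $\omega_k$, then
\[
\Big\|\sum_k\psi_k*u_k\Big\|_{X^{s,p}(\C^n)}\lesssim\big\|\big(2^{ks}\|\kappa_ku_k\|_{L^p}\big)_k\big\|_{\ell^p}.
\]
\end{lemma}

\begin{proof}
The moment conditions give $|\Delta_i(\psi_k*u_k)|\lesssim_L2^{-L|i-k|}\Mc u_k$ for every $L$. This proves the case $p=\infty$. For $p<\infty$, the Fefferman--Stein inequality bounds the left-hand side by $\|\sum_k2^{ks}|u_k|\|_{L^p}$. Since $\sum_k\kappa_k^{-1}\mathbf 1_{\omega_k}\lesssim1$, we have $\sum_k2^{ks}|u_k|\lesssim\sup_k2^{ks}\kappa_k|u_k|$, and the result follows.
\end{proof}

\begin{lemma}\label{lem:ana}
Let $s\in\R$, $1<p\le\infty$, $N\ge0$ and $\chi\in C_c^\infty(\B)$. If $h\in X^{s,p}(\Om)$ is harmonic in $\Om$, then
\[
\big\|\big(2^{ks}\|\kappa_k^N\,\phi_k*(\chi h)\|_{L^p(\omega)}\big)_k\big\|_{\ell^p}\lesssim\|h\|_{s,p}.
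\]
If $\omega$ is replaced by a subset at positive distance from $\supp\chi$, then $2^{ks}$ can be replaced by $2^{k(s+1)}$.
\end{lemma}

\begin{proof}
Let $G=\Mc(\sup_i2^{is}|\Delta_i\Ec h|)$, so that $\|G\|_{L^p}\lesssim\|h\|_{s,p}$. Fix a positive integer $l\ge s+N+1$. Let $\theta$ be a smooth radial function supported in the unit ball, with integral $1$, and set $\theta_j=2^{2nj}\theta(2^j\cdot)$. For $|\alpha|\le l$, $j\ge0$ and any $L$,
\[
|\partial^\alpha\theta_j*\Delta_i\Ec h|\lesssim2^{il}\min(1,2^{(j-i)L})\Mc(\Delta_i\Ec h).
\]
Given $x\in\Om$, choose $j$ with $2^{-j}<\delta(x)\lesssim2^{-j}$ and sum over $i$. The mean value property gives $|\partial^\alpha h|\lesssim\delta^{s-l}G$ on $\Om$. Hence $|\partial^\alpha(\chi h)|\lesssim\delta^{s-l}G$ on $\omega$ for $|\alpha|\le l$.

For $x\in\omega$ and $k\ge1$, apply Taylor's formula with integral remainder to $y\mapsto(\chi h)(x+2^{-k}y)$ at a fixed point of the convex set $\Gamma$. The moments of $\phi_1$ vanish, so
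\[
|\phi_k*(\chi h)(x)|\le2^{-kl}\sum_{|\alpha|\le l}\int_\Gamma|\partial^\alpha(\chi h)(x+2^{-k}y)|\,d\sigma(y),
\]
where $\sigma$ is a fixed measure with $\int\br y\,d\sigma<\infty$. After enlarging $\sigma$ this also holds for $k=0$. By \eqref{eq:cone} we have $2^k\delta(x+2^{-k}y)\ge c_\omega\kappa_k(x)$. Therefore
\[
2^{ks}\kappa_k(x)^N|\phi_k*(\chi h)(x)|\lesssim\int_\Gamma G_k(x+2^{-k}y)\,d\sigma(y),\qquad G_k=(2^k\delta)^{-1}\mathbf 1_{\omega_k}G.
\]
Since $\sum_kG_k\lesssim G$, Minkowski's inequality gives the first claim. For $x$ away from $\supp\chi$ only the set $|y|\gtrsim2^k$ contributes, and its $\sigma$-measure is $O(2^{-k})$.
\end{proof}

\section{Holomorphic Weights on $C^{1,1}$ Domains}\label{sec:wt}

We recall the formalism of \cite{And03}; see also \cite{BA82,Got08}. Let $\eta=\zeta-z$, and consider forms in $d\zeta,d\bar\zeta,d\bar z$. A subscript $k$ denotes the component of degree $k$ in $d\zeta$. Let $\iota_\eta$ be contraction with $2\pi i\sum\eta_j\partial/\partial\zeta_j$. Then $\nabla_\eta=\iota_\eta-\dbar$ is an antiderivation with $\nabla_\eta^2=0$. The Bochner--Martinelli form is
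\[
B=\sum_{k=1}^nb\wedge(\dbar b)^{k-1},\qquad b=\frac{\sum\bar\eta_j\,d\zeta_j}{2\pi i|\eta|^2}.
\]
The coefficients of $B_k$ are homogeneous of degree $1-2k$ in $\eta$.

A \emph{holomorphic weight} on an open set $D$ is a smooth form $g=g_0+\dots+g_n$ on $D\times D$, holomorphic in $z$ and free of $d\bar z$, such that $g_k$ has bidegree $(k,k)$, $\nabla_\eta g=0$ and $g_0(z,z)=1$. Products of holomorphic weights are holomorphic weights. The weighted Koppelman formula states that, for $(0,q)$ forms $f\in C_c^1(D)$ with $q\ge1$,
\begin{equation}\label{eq:kop}
f=\dbar\Kc f+\Kc\dbar f,\qquad \Kc f(z)=\pm\int_{\zeta\in D}(B\wedge g)_n\wedge f,
\end{equation}
with a sign depending only on the degree. The usual third term $\int g_n\wedge f$ vanishes for degree reasons.

Let $\B'\Subset\B''$ be balls, let $\rho\in C^{1,1}(\overline{\B''})$ be strictly plurisubharmonic, and let $G=\B'\cap\{\rho<0\}$. Write $\ell_a(v)=\sum\rho_{z_j}(a)v_j$, so that
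\begin{equation}\label{eq:taylor}
|\rho(z)-\rho(a)-2\RE\ell_a(z-a)|\lesssim|z-a|^2,\qquad|\ell_z(v)-\ell_a(v)|\lesssim|z-a||v|.
\end{equation}
For $\zeta,z\in G$ put
\[
\|v\|_\zeta^2=\frac{|\ell_\zeta(v)|^2}{\rho(\zeta)^2}+\frac{|v|^2}{|\rho(\zeta)|},\qquad
\Phi(\zeta,z)=|\rho(\zeta)|+|\ell_\zeta(\eta)|+|\eta|^2.
\]
By \eqref{eq:taylor}, $|\rho(z)|\lesssim\Phi(\zeta,z)$. Let $|\cdot|_\zeta$ be the norm on forms induced by $\|\cdot\|_\zeta$.

\begin{prop}\label{prop:wt}
For every $N$ there is a holomorphic weight $g$ on $G$ with
\[
|g(\zeta,z)|_\zeta\lesssim\big(|\rho(\zeta)|/\Phi(\zeta,z)\big)^N.
\]
\end{prop}

We use two classical theorems on a pseudoconvex open set $U\subset\C^d$.
\begin{itemize}
\item (H\"ormander \cite[Theorem 4.4.2]{Hor90}.) If $\psi$ is plurisubharmonic and $\dbar f=0$, there is $u$ with $\dbar u=f$ and $\int|u|^2e^{-\psi}\br z^{-4}\le\int|f|^2e^{-\psi}$.
\item (Skoda \cite[Th\'eor\`eme 1]{Sko72}.) Let $f,h_1,\dots,h_r$ be holomorphic, $k=\min(d,r-1)$ and $\alpha>1$. Then $f=\sum S_jh_j$ with $S_j$ holomorphic and $\int|S|^2|h|^{-2\alpha k}\le\frac\alpha{\alpha-1}\int|f|^2|h|^{-2\alpha k-2}$.
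\end{itemize}
In both statements the last integral is assumed finite.

\begin{proof}[Proof of Proposition~\ref{prop:wt}]
Fix $a\in G$ and let $\ve=|\rho(a)|$. The set $G_a=\B''\cap\{\rho<\ve\}$ is pseudoconvex. Choose complex affine coordinates $Z=Z(z)$ with $|Z|=\|z-a\|_a$. All constants below are independent of $a$, and all integrals are taken in these coordinates.

By \eqref{eq:taylor} there is $c_0>0$ with two properties. First, if $|Z(\zeta)|<c_0$, then $\zeta\in\B''$, $|\rho(\zeta)+\ve|\le\ve/2$ and $\|\cdot\|_\zeta\approx\|\cdot\|_a$. Second,
\begin{equation}\label{eq:ball}
z\in G,\quad\|z'-z\|_a<c_0/\br{Z(z)}\quad\Longrightarrow\quad z'\in G_a.
\end{equation}
Indeed, if $r=\|z'-z\|_a$, then $|z'-z|\le r\sqrt\ve$ and $|\rho(z')-\rho(z)|\lesssim\ve(r+|Z(z)|r+r^2)$.

\emph{Step 1: a plurisubharmonic function.} Let $T=\ve^2+|\ell_a(z-a)|^2+|z-a|^4$. On $G_a$ we have $\ve<2\ve-\rho\lesssim T^{1/2}$. The Levi form of $\log T$ at $z$ on a vector $v$ is at most
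\[
\frac{|\ell_a(v)|^2+4|z-a|^2|v|^2}T\lesssim\frac{|\ell_z(v)|^2}{T}+\frac{|v|^2}{T^{1/2}}\lesssim\frac{|\ell_z(v)|^2}{(2\ve-\rho)^2}+\frac{|v|^2}{2\ve-\rho}.
\]
Almost everywhere, the last expression is bounded by a constant times the Levi form of $-\log(2\ve-\rho)$. So for a large constant $A$ the locally $C^{1,1}$ function
\[
\psi=-A\log(2-\rho/\ve)-\log(T/\ve^2)
\]
is plurisubharmonic on $G_a$. It is bounded for $|Z|<c_0$, and $e^{-\psi}\ge T/\ve^2\ge\br Z^2/2$ on $G_a$.

\emph{Step 2: a decaying holomorphic function.} Let $\chi(Z)$ be a cutoff supported in $|Z|<c_0$ and equal to $1$ for $|Z|\le c_0/2$. Solve $\dbar u=\dbar\chi$ on $G_a$ by H\"ormander's theorem with the weight $(2n+3)\psi+n\log|Z|^2$. The singularity of the weight forces $u=0$ at $Z=0$. Thus $F=\chi-u$ is holomorphic, $F(0)=1$, and $\int_{G_a}|F|^2\br Z^{2n+2}\lesssim1$. By \eqref{eq:ball} and the mean value inequality, $|F|\lesssim\br Z^{-1}$ on $G$. Also $F$ and its gradient are bounded for $|Z|\le3c_0/4$. Hence $|F|\ge\yh$ for $|Z|<c_1$, with a constant $c_1\le c_0/4$.

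\emph{Step 3: division.} On the product $\{|Y|<c_0/2\}\times G_a$, Step 2 gives
\[
\iint|F(Y)-F(Z)|^2|Y-Z|^{-2n-1}\lesssim1.
\]
Apply Skoda's theorem with $h=Y-Z$, $k=n-1$ and $2\alpha k=2n-1$. We get
\[
F(Y)-F(Z)=\sum_jS_j(Y,Z)(Y_j-Z_j),\qquad\iint|S|^2|Y-Z|^{1-2n}\lesssim1.
\]
By \eqref{eq:ball} again, $|S|\lesssim\br Z^{2n}$ for $|Y|<c_1$ and $z\in G$. With $Y=Z(\zeta)$ define
\[
Q^a=\frac1{2\pi iF(Y)}\sum_jS_j(Y,Z)\,dY_j.
\]
This form is holomorphic in both variables for $\|\zeta-a\|_a<c_1$ and $z\in G$, and $1-\iota_\eta Q^a=F(Z)/F(Y)$. Let $t=1+\|\eta\|_\zeta$, so that $t\approx\br Z$. Then
\[
|1-\iota_\eta Q^a|\lesssim t^{-1},\qquad|Q^a|_\zeta\lesssim t^{2n}.
\]

\emph{Step 4: patching.} The first property of $c_0$ says that the metric $\|\cdot\|_\zeta$ is slowly varying. So there is a smooth locally finite partition of unity $(\chi_\nu)$ on $G$ with bounded overlap, such that $|d\chi_\nu|_\zeta\lesssim1$ and $\chi_\nu$ is supported in $\{\|\zeta-a_\nu\|_{a_\nu}<c_1\}$ for some $a_\nu\in G$; see \cite[Section 1.4]{Hor83}. Let $Q=\sum\chi_\nu(\zeta)Q^{a_\nu}$. Then $|1-\iota_\eta Q|\lesssim t^{-1}$, and $\dbar Q=\sum\dbar\chi_\nu\wedge Q^{a_\nu}$ satisfies $|\dbar Q|_\zeta\lesssim t^{2n}$. For an integer $L\ge n$,
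\[
g=(1-\nabla_\eta Q)^L=(1-\iota_\eta Q+\dbar Q)^L
\]
is a holomorphic weight. At most $n$ factors $\dbar Q$ occur in any term, so $|g|_\zeta\lesssim t^{2n^2+n-L}$. Since $\Phi/|\rho(\zeta)|\le t^2$, it suffices to take $L$ large.
\end{proof}

\section{Kernel Estimate}\label{sec:ker}

Let $\rho_1,\dots,\rho_m\in C^{1,1}(\overline{\B''})$ be strictly plurisubharmonic, and suppose that
\[
D=\{z\in\B':\rho_1(z)<0,\dots,\rho_m(z)<0\}\Subset\B'.
\]
No transversality is assumed. From now on $N=2n+4$. Let $g^j$ be the weight of Proposition~\ref{prop:wt} for $\rho_j$, with exponent $N+2n$. Define $\Kc$ by \eqref{eq:kop} with $g=g^1\wedge\dots\wedge g^m$.

For $z$ in a compact subset of $D$ we have, in the Euclidean norm,
\begin{equation}\label{eq:vanish}
|g(\zeta,z)|\lesssim\prod_j|\rho_j(\zeta)|^N\lesssim\dist(\zeta,bD).
\end{equation}
Take cutoffs in $C_c^\infty(D)$ which equal $1$ at distance $\ge\ve$ from $bD$ and have gradient $O(1/\ve)$, and let $\ve\to0$. By \eqref{eq:vanish}, formula \eqref{eq:kop} extends to all $f\in C^1(\overline D)$. This section is devoted to the following estimate.

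\begin{thm}\label{thm:ker}
Let $c>0$, $\la\ge1$, $\kappa=1+\la\min_j|\rho_j|$ and $D_\la=\{z\in D:\la\min_j|\rho_j(z)|\ge c\}$. For $1\le p\le\infty$ and $f\in C^1(\overline D)$,
\begin{equation}\label{eq:ker}
\|\kappa\,\Kc f\|_{L^p(D_\la)}\lesssim\la^{-\yh}\|\kappa^Nf\|_{L^p(D)}+\la^{-1}\|\kappa^N\dbar f\|_{L^p(D)},
\end{equation}
uniformly in $\la$. If $|\rho_j|\ge c$ on $\supp f$ for all $j\ge2$, the last term can be omitted.
\end{thm}

We first prove a lemma about forms in the single variable $\eta\in\C^n$. Let $w_1,\dots,w_m$ be complex linear functions of $\eta$. For $J\subseteq\{1,\dots,m\}$ write $dw_J=\bigwedge_{j\in J}dw_j$ and $\br w_J=\prod_{j\in J}\br{w_j}$. Call a covector $\xi$ at the point $\eta$ \emph{admissible} if each $\xi_k$ has bidegree $(k,k)$ and
\begin{equation}\label{eq:adm}
\xi=\sum_{J,J'}\frac{dw_J\wedge d\bar w_{J'}\wedge\xi_{J,J'}}{\br w_J\br w_{J'}\br w_{J\triangle J'}^{1/2}},\qquad|\xi_{J,J'}|\le1.
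\end{equation}
Here $J\triangle J'$ is the symmetric difference. The factors $\br{w_j}^{-2}dw_j\wedge d\bar w_j$ have logarithmically divergent integrals. The lemma will allow us to discard all but boundedly many of the scales that cause this divergence.

\begin{lemma}\label{lem:log}
Let $R>0$. On $\{|\eta|\le R\}$ there are a smooth form $M$, with $M_k$ of bidegree $(k,k-1)$, and functions $A_k,A_k'\ge0$, such that every admissible $\xi$ at $\eta$ satisfies
\[
|((1-\nabla_\eta M)\wedge\xi)_k|\le A_k(\eta),\qquad|(M\wedge\xi)_k|\le A_k'(\eta),
\]
and
\[
\int_{|\eta|\le R}A_k\lesssim R^{2(n-k)}\br R^{2n},\qquad\int_{|\eta|\le R}A_k'\lesssim R^{2(n-k)+1}\br R^{2n}.
\]
The constants depend only on $m$ and $n$.
\end{lemma}

\begin{proof}
Divide the ball into the cells
\[
E_r=\{|\eta|\le R:\ r_j\le\br{w_j}<er_j\text{ for all }j\},\qquad r_j\in\{1,e,e^2,\dots\}.
\]
Write $r_J=\prod_{j\in J}r_j$ and $y_J=R^{|J|}|dw_J|/r_J$. We only need to consider sets $J$ with $dw_J\ne0$. Using $(w_j)_{j\in J}$ as coordinates on the orthogonal complement of their common kernel, we get $|E_r|\lesssim R^{2n}y_J^{-2}$. Applying this to both $J$ and $J'$ gives
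\begin{equation}\label{eq:cell}
\int_{E_r}\frac{|dw_J||dw_{J'}|}{\br w_J\br w_{J'}}\lesssim R^{2n-|J|-|J'|}\min\Big(\frac{y_J}{y_{J'}},\frac{y_{J'}}{y_J}\Big).
\end{equation}

Let $\Sigma$ be the set of all numbers $R^{|J|-|J'|}|dw_J|/|dw_{J'}|$. It contains $1$ and has at most $4^m$ elements. For $w\in\C$ let $\mathsf d(w)=\dist(\log\br w,\log\Sigma)$. For $l\ge1$ choose a smooth $\theta_l:\C\to[0,1]$ with
\[
\theta_l=1\text{ where }\mathsf d\le l,\qquad\theta_l=0\text{ where }\mathsf d\ge l+1,\qquad|\nabla\theta_l(w)|\lesssim\br w^{-1}.
\]
Since $1\in\Sigma$, we have $\theta_l(w)=1$ for $|w|\le1$. Put $\sigma^j=dw_j/(2\pi iw_j)$ and
\[
\gamma^{j,l}=1-\nabla_\eta\big((1-\theta_l(w_j))\sigma^j\big)=\theta_l(w_j)-\dbar(\theta_l(w_j))\wedge\sigma^j.
\]
Terms containing $\sigma^j$ are understood to be zero where $|w_j|\le1$. The forms $\gamma^{j,l}$ are smooth and $\nabla_\eta$-closed, and they equal $1$ on the ball for large $l$. Define the finite sum
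\[
M=\sum_{l\ge1}\sum_{j=1}^mM^{j,l},\qquad M^{j,l}=(\theta_{l+1}-\theta_l)(w_j)\,\sigma^j\wedge\bigwedge_{i<j}\gamma^{i,l+1}\wedge\bigwedge_{i>j}\gamma^{i,l}.
\]
The sum $\nabla_\eta M$ telescopes, and $1-\nabla_\eta M=\bigwedge_j\gamma^{j,1}$.

We have $\gamma^{i,l}=O(1)+O(\br{w_i}^{-2})\,dw_i\wedge d\bar w_i$ with scalar coefficients. So multiplication by $\gamma^{i,l}$ preserves admissibility up to a constant factor. The support of $\bigwedge_j\gamma^{j,1}$ meets $O(1)$ cells. In bidegree $(k,k)$ only terms with $|J|,|J'|\le k$ occur. Thus \eqref{eq:cell} gives a majorant $A_k$ as required.

The support of $M^{j,l}$ meets $O(l^m)$ cells, and on it $\mathsf d(w_j)\ge l$. On such a cell, $|(M^{j,l}\wedge\xi)_k|$ is bounded by a constant times the sum of the terms
\begin{equation}\label{eq:term}
\frac{|dw_J||dw_{J'}|}{\br w_J\br w_{J'}}\;r_{I\triangle J'}^{-1/2},\qquad J=I\cup\{j\},\quad j\notin I,\quad|J|\le k,\quad|J'|\le k-1.
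\end{equation}
If $j\in J'$, then $r_{I\triangle J'}\ge r_j\ge e^{l-1}$, because $1\in\Sigma$. If $j\notin J'$, we write $y_J/y_{J'}=(t/r_j)(r_{J'}/r_I)$ with $t\in\Sigma$. Here $|\log(t/r_j)|\ge l-1$, so
\[
\min\Big(\frac{y_J}{y_{J'}},\frac{y_{J'}}{y_J}\Big)\le\min(1,e^{1-l}r_{I\triangle J'})\lesssim e^{-l/2}r_{I\triangle J'}^{1/2}.
\]
In both cases, by \eqref{eq:cell}, the integral of \eqref{eq:term} over the cell is $O(e^{-l/2}R^{2(n-k)+1}\br R^{2n})$. Since $\sum_l l^me^{-l/2}<\infty$, the sum of these majorants is the required $A_k'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ker}]
Dilate $\C^n$ by $\sqrt\la$ and replace $\rho_j$ by $\la\rho_j(\cdot/\sqrt\la)$. This preserves $B$, the constants in \eqref{eq:taylor}, the metrics $\|\cdot\|_\zeta$ and the estimate of Proposition~\ref{prop:wt}. It multiplies the coefficients of a $(0,q)$ form by $\la^{-q/2}$. Hence it suffices to prove \eqref{eq:ker} with $\la=1$, with a constant depending only on these data and on $c,m,n$.

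Tile $\C^n$ by unit cubes. Let $P$ be a cube of the tiling that meets $D_\la$. Fix $a\in P\cap D_\la$, and let $w_j=\ell_{j,a}(\eta)$, where $\ell_j,\Phi_j$ are the quantities of Section~\ref{sec:wt} for $\rho_j$. Let $z\in P\cap D_\la$. Since $\Phi_j\gtrsim|\rho_j(z)|\ge c$, \eqref{eq:taylor} gives
\begin{equation}\label{eq:Phi}
\Phi_j\gtrsim\kappa(z)+\br\eta^2+\br{w_j},\qquad|\ell_{j,\zeta}-\ell_{j,a}|\lesssim\br\eta\lesssim\Phi_j^{1/2}.
\end{equation}
We keep $z$ fixed and regard all forms as forms in $\eta$.

A $(1,0)$ covector of length one for the $j$th metric has the form $\alpha\ell_{j,\zeta}/|\rho_j(\zeta)|+O(|\rho_j(\zeta)|^{-1/2})$ with a scalar $|\alpha|\le1$. By \eqref{eq:Phi} it equals
\[
\frac{\Phi_j}{|\rho_j(\zeta)|}\Big(\alpha\frac{dw_j}{\Phi_j}+O(\Phi_j^{-1/2})\Big).
\]
Expand $g^j$ in an orthonormal coframe. Each of $dw_j$ and $d\bar w_j$ occurs at most once in a term. If exactly one of them occurs, there is also a factor $O(\Phi_j^{-1/2})$, because the bidegree is $(k,k)$. Therefore
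\[
g^j=\Big(\frac{|\rho_j(\zeta)|}{\Phi_j}\Big)^N\Big(O(1)+\frac{dw_j\wedge O(1)+d\bar w_j\wedge O(1)}{\br{w_j}^{3/2}}+\frac{dw_j\wedge d\bar w_j\wedge O(1)}{\br{w_j}^2}\Big).
\]
Every ratio $|\rho_j(\zeta)|/\Phi_j$ is at most $1$, and for some $j$ we have $|\rho_j(\zeta)|\le\kappa(\zeta)$. By \eqref{eq:Phi} it follows that
\begin{equation}\label{eq:gW}
g=CW\xi,\qquad W=\kappa(\zeta)^N\kappa(z)^{-1}\br\eta^{4-2N},
\end{equation}
with $\xi$ admissible at each point. One power of $\Phi_j^{-1}$ has not been used in \eqref{eq:gW}.

Decompose $B$ by a dyadic partition of unity in $|\eta|$. Each coefficient of $\Kc f(z)$ becomes a sum, over $1\le k\le n$ and $R\in2^{\mathbb Z}$, of integrals $\int_D\beta\wedge g_{n-k}\wedge f$. Here $\beta$ is a smooth form in $\eta$, supported in $R/4\le|\eta|\le R$, with $|\beta|+R|\nabla\beta|\lesssim R^{1-2k}$. Take $M$ from Lemma~\ref{lem:log} for this $R$. Since $\nabla_\eta g=0$,
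\[
g_{n-k}=((1-\nabla_\eta M)\wedge g)_{n-k}+\iota_\eta(M\wedge g)_{n-k+1}-\dbar(M\wedge g)_{n-k}.
\]
Integrate the last term by parts. By \eqref{eq:vanish} there is no boundary contribution. We obtain
\[
\Big|\int_D\beta\wedge g_{n-k}\wedge f\Big|\lesssim\int_{D\cap\{R/4\le|\eta|\le R\}}W\,L_{k,R}(\eta)\,(|f|+|\dbar f|)\,dV(\zeta),
\]
where
\[
L_{k,R}=R^{1-2k}\big(A_{n-k}+RA'_{n-k+1}+(1+R^{-1})A'_{n-k}\big),\qquad\int_{|\eta|\le R}L_{k,R}\lesssim(R+R^2)\br R^{2n}.
\]
Recall that $4-2N=-4n-4$. Summing over $k$ and $R$, we find a function $L_P\ge0$, depending on $P$ but not on $z$, such that for $z\in P\cap D_\la$,
\[
\kappa(z)|\Kc f(z)|\le\int_DL_P(\zeta-z)\,\kappa^N(|f|+|\dbar f|)(\zeta)\,dV(\zeta),\qquad\int L_P\br\eta^{2n+1}\lesssim\sum_R\frac{R+R^2}{\br R^3}\lesssim1.
\]
The integral of this kernel in $\zeta$ is bounded. Its integral in $z$ over all cubes is at most $C\sum_P\br{\dist(\zeta,P)}^{-2n-1}\lesssim1$. Schur's test now gives \eqref{eq:ker}.

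Under the last hypothesis of the theorem, on $\supp f$ we have $g^j=O(1)$ for $j\ge2$ and $|\rho_1|\lesssim\kappa$, also after the dilation. Using the remaining power of $\Phi_1^{-1}$, we get $g=CW\br{w_1}^{-1}\xi$, where $\xi$ is admissible for the single function $w_1$. The factor $\br{w_1}^{-1}$ makes the bounds \eqref{eq:cell} summable over the cells. So the argument works with $M=0$, and $\dbar f$ does not appear.
\end{proof}

\section{H\"ormander's Estimate in $L^p$}\label{sec:Lp}

In this section we prove Theorem~\ref{thm:Lp}. We apply the Bochner--Kodaira identity to a form $f$ with a weight that depends on $|f|$ itself.

Write $\partial_j=\partial/\partial z_j$ and $\dbar_j=\partial/\partial\bar z_j$, acting on coefficients. Let $\iota_j$ be the adjoint of $d\bar z_j\wedge$, and let $\vartheta_\psi=e^\psi\vartheta e^{-\psi}=-\sum\iota_j(\partial_j-\partial_j\psi)$. The pointwise inner product $(\cdot,\cdot)$ is linear in its first argument. For a smooth real function $\Psi$ and a smooth compactly supported $(0,q)$ form $\phi$, the Bochner--Kodaira identity reads
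\begin{equation}\label{eq:BK}
\int(|\dbar\phi|^2+|\vartheta_\Psi\phi|^2)e^{-\Psi}=\int\Big(\sum_{j,k}\partial_j\dbar_k\Psi\,(\iota_j\phi,\iota_k\phi)+\sum_j|\dbar_j\phi|^2\Big)e^{-\Psi}.
\end{equation}
Fix $\ve>0$ and let $a=1-\frac p2\in[0,\yh)$. To a $(0,q)$ form $f$, $q\ge1$, we associate
\[
\nu=\ve+|f|^2,\qquad W=\nu^{-a/2}f,\qquad\alpha=\nu^{-a}f.
\]

\begin{lemma}\label{lem:apriori}
Let $\psi$ be smooth on an open set $D$, with $i\partial\dbar\psi\ge\tau\,i\partial\dbar|z|^2$ for a continuous $\tau\ge0$. Suppose that $W\in H^{1,2}_{\rm loc}(D)$, and let $\chi$ be a real Lipschitz function with compact support in $D$. Then
\begin{equation}\label{eq:apriori}
\int\tau\chi^2|W|^2e^{-\psi}\le K_p\int\Big(\chi^2\nu^a|\vartheta_\psi\alpha|^2+\chi^2\nu^{-a}|\dbar f|^2+|\dbar\chi|^2|W|^2\Big)e^{-\psi},
\end{equation}
where $K_p$ depends only on $p$.
\end{lemma}

\begin{proof}
Assume first that $f$ and $\chi$ are smooth. We use \eqref{eq:BK} with $\phi=\chi f$ and $\Psi=\psi+a\log\nu$. Put $b_k=(\dbar_kf,f)/\nu$ and $c_k=(\partial_kf,f)/\nu$. Then $\dbar_k\log\nu=b_k+\bar c_k$, and a second differentiation gives
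\begin{equation}\label{eq:lognu}
\partial_j\dbar_k\log\nu=\partial_jb_k+\dbar_k\bar b_j+P_{jk}-Q_{jk},
\end{equation}
where
\[
P_{jk}=\frac{(\partial_jf,\partial_kf)}\nu-c_j\bar c_k,\qquad Q_{jk}=\frac{(\dbar_kf,\dbar_jf)}\nu-b_k\bar b_j.
\]
By the Cauchy--Schwarz inequality, $P$ and $Q$ are positive semidefinite. Set
\[
S^2=\chi^2\sum_j|\dbar_jf|^2,\qquad\beta^2=\chi^2\nu|b|^2\le S^2,\qquad E=|\vartheta_\Psi\phi|+|\dbar\phi|+|\dbar\chi||f|.
\]
The Hermitian matrix $(\iota_j\phi,\iota_k\phi)$ lies between $0$ and $|\phi|^2I$, and its trace is $q|\phi|^2$. Hence
\begin{equation}\label{eq:PQ}
\sum_{j,k}(\partial_j\dbar_k\psi+aP_{jk}-aQ_{jk})(\iota_j\phi,\iota_k\phi)\ge\tau|\phi|^2-a(S^2-\beta^2).
\end{equation}

The first two terms of \eqref{eq:lognu} give complex conjugate contributions. Integrate by parts and use $\sum_jd\bar z_j\wedge\iota_k\dbar_j\phi=\dbar_k\phi-\iota_k\dbar\phi$:
\[
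\int\sum_{j,k}\partial_jb_k\,(\iota_j\phi,\iota_k\phi)e^{-\Psi}=\int\sum_kb_k\big[(\vartheta_\Psi\phi,\iota_k\phi)+(\phi,\iota_k\dbar\phi)-(\phi,\dbar_k\phi)\big]e^{-\Psi}.
\]
We have $\sum_kb_k(\phi,\dbar_k\phi)=\beta^2+\chi|f|^2\sum_kb_k\partial_k\chi$. So the real part of the last integrand is at least $-(\beta^2+\beta E)e^{-\Psi}$. Also $\sum_j|\dbar_j\phi|^2\ge S^2-2SE$. Together with \eqref{eq:PQ} and $\beta\le S$, this shows that the right-hand side of \eqref{eq:BK} is at least
\[
\int\big(\tau|\phi|^2+(1-2a)S^2-3SE\big)e^{-\Psi}\ge\int\Big(\tau|\phi|^2-\frac9{4(p-1)}E^2\Big)e^{-\Psi}.
\]
Here we used $1-2a=p-1>0$. The left-hand side of \eqref{eq:BK} is at most $\int E^2e^{-\Psi}$. Finally,
\[
E\le|\chi|(|\vartheta_\Psi f|+|\dbar f|)+3|\dbar\chi||f|,\qquad\vartheta_\Psi f=\nu^a\vartheta_\psi\alpha,\qquad e^{-\Psi}=\nu^{-a}e^{-\psi}.
\]
This gives \eqref{eq:apriori} for smooth $f$ and $\chi$.

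For the general case, note that $f\mapsto W$ is a diffeomorphism of the space of $(0,q)$ covectors. The singular values of its differential lie between $(1-a)\nu^{-a/2}$ and $\nu^{-a/2}$. So for smooth forms
\begin{equation}\label{eq:chain}
\nabla f=\nu^{a/2}m_1(W)\nabla W,\qquad\nabla\alpha=\nu^{-a/2}m_2(W)\nabla W,
\end{equation}
with $m_1,m_2$ bounded and continuous. Approximate $W$ by smooth forms in $H^{1,2}_{\rm loc}$ and almost everywhere. Since $\ve^{a/2}\le\nu^{a/2}\le C_\ve(1+|W|)$, the forms $f,\alpha$ and the right-hand sides of \eqref{eq:chain} converge in $L^1_{\rm loc}$. Thus \eqref{eq:chain} holds in the limit. The quantities $\nu^{-a/2}\dbar f$ and $\nu^{a/2}\vartheta_\psi\alpha$ then converge in $L^2_{\rm loc}$, so \eqref{eq:apriori} holds in the limit too. Mollification extends it to Lipschitz $\chi$.
\end{proof}

\begin{lemma}\label{lem:reg}
If $f\in L^p_{\rm loc}$, $\dbar f=0$ and $\vartheta\alpha\in L^{p'}_{\rm loc}$, then $W\in H^{1,2}_{\rm loc}$.
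\end{lemma}

\begin{proof}
We have $|W|^2\le|f|^p$ and $|\alpha|\le|f|^{p-1}\in L^{p'}_{\rm loc}$. For a cutoff $\chi_1$ we can write $\chi_1\alpha=\dbar\Nc\vartheta(\chi_1\alpha)+\vartheta\dbar\Nc(\chi_1\alpha)$. By the Calder\'on--Zygmund estimates, locally $\alpha=\alpha_1+\vartheta\alpha_2$ with $\alpha_1,\alpha_2\in H^{1,p'}$.

Let $d_h u=u(\cdot+h)-u$, and let $\chi$ be a smooth cutoff with small support. Since $\dbar f=0$,
\[
\int\chi^2(d_hf,d_h\alpha)=\int\chi^2(d_hf,d_h\alpha_1)+2\int\chi(\dbar\chi\wedge d_hf,d_h\alpha_2)=O(|h|)\,\|\chi d_hf\|_{L^p}.
\]
Put $\tilde\nu=\nu+\nu(\cdot+h)$. We use the elementary inequalities (see \cite[Section 2]{AF89})
\[
|d_hW|^2\lesssim\tilde\nu^{-a}|d_hf|^2\lesssim\RE(d_hf,d_h\alpha).
\]
Let $I_h=\int\chi^2\tilde\nu^{-a}|d_hf|^2$, which is finite. As $\nu^{p/2}\in L^1_{\rm loc}$, H\"older's inequality gives $\|\chi d_hf\|_{L^p}\lesssim I_h^{1/2}$. Hence $I_h\lesssim|h|I_h^{1/2}$, and so $\|\chi d_hW\|_{L^2}=O(|h|)$.
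\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Lp}]
Assume first that $D$ is bounded, and that $\psi$ is smooth and $\tau$ is positive and continuous near $\overline D$. Let $\gamma\in C_c^\infty(D)$ be a $(0,q)$ form. Put $v=\vartheta_\psi\gamma$ and
\[
\|v\|_*=\Big(\int|v|^{p'}\tau^{1-\frac{p'}2}e^{-\psi}\Big)^{\frac1{p'}}.
\]
Since $(1-\frac{p'}2)(1-p)=1-\frac p2$, the Hahn--Banach theorem reduces the assertion to
\begin{equation}\label{eq:dual}
\Big|\int(\var,\gamma)e^{-\psi}\Big|\le K_p^{1/2}\Big(\int|\var|^p\tau^{1-p}e^{-\psi}\Big)^{\frac1p}\|v\|_*.
\end{equation}

Let $\sigma$ be a smooth strictly plurisubharmonic exhaustion of $D$ with $\sigma<0$ on $\supp\gamma$. Let $\chi=\min(1,A\dist(\cdot,bD))$, with $A$ so large that $\chi=1$ on $\{\sigma\le1\}$. Add to $\psi$ a smooth, convex, rapidly increasing function of $\sigma$ that vanishes for $\sigma\le0$. This gives a weight $\tilde\psi\ge\psi$, equal to $\psi$ near $\supp\gamma$, whose least Levi eigenvalue $\tilde\tau$ satisfies
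\begin{equation}\label{eq:tt}
\chi^2\tilde\tau\ge\tau+K_p|\dbar\chi|^2\quad\text{almost everywhere in }D.
\end{equation}

The $\dbar$-closed $(0,q)$ forms make up a closed subspace of $L^p(D,e^{-\tilde\psi}dV)$. On it the functional
\[
f\mapsto\frac1p\int(\ve+|f|^2)^{p/2}e^{-\tilde\psi}-\RE\int(f,\gamma)e^{-\tilde\psi}
\]
is convex, continuous and coercive. Let $f$ be a minimizer, with its associated $\nu,W,\alpha$. The Euler--Lagrange equation is
\begin{equation}\label{eq:EL}
\int(f',\alpha)e^{-\tilde\psi}=\int(f',\gamma)e^{-\psi}\qquad\text{for all $\dbar$-closed }f'\in L^p(D,e^{-\tilde\psi}dV).
\end{equation}
Taking for $f'$ the $\dbar$ of a test form gives $\vartheta_{\tilde\psi}\alpha=v$. By Lemma~\ref{lem:reg}, $W\in H^{1,2}_{\rm loc}$.

Apply Lemma~\ref{lem:apriori} with $\tilde\psi$, $\tilde\tau$ and the cutoff $\max(\chi-t,0)$, and let $t\downarrow0$. The integral $\int|\dbar\chi|^2|W|^2e^{-\tilde\psi}$ is finite, so it can be absorbed by \eqref{eq:tt}. With H\"older's inequality we get
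\[
I:=\int\tau|W|^2e^{-\tilde\psi}\le K_p\int\nu^a|v|^2e^{-\tilde\psi}\le K_p\Big(\int\tau\nu^{p/2}e^{-\tilde\psi}\Big)^{1-\frac2{p'}}\|v\|_*^2.
\]
Here $I$ is finite and $\nu^{p/2}\le|W|^2+\ve^{p/2}$. Therefore $\limsup_{\ve\to0}I^{1/p'}\le K_p^{1/2}\|v\|_*$. On the other hand $|\alpha|^{p'}\le|W|^2$. So \eqref{eq:EL} with $f'=\var$ gives
\[
\Big|\int(\var,\gamma)e^{-\psi}\Big|\le\Big(\int|\var|^p\tau^{1-p}e^{-\psi}\Big)^{\frac1p}I^{\frac1{p'}}.
\]
Letting $\ve\to0$ proves \eqref{eq:dual}.

In general, exhaust $D$ by pseudoconvex sets $D_i\Subset D$. Choose mollifications $\psi_i\downarrow\psi$ whose Levi forms are at least $\tau/2$ near $\overline{D_i}$. Solve on $D_i$ with the weight $\psi_i$, and take a weak limit in $L^p_{\rm loc}$. The estimate passes to the limit by lower semicontinuity and monotone convergence.
\end{proof}

\begin{cor}\label{cor:Lp}
Let $D$ be pseudoconvex and let $\rho<0$ be strictly plurisubharmonic on $D$. Let $1<p\le2$, $t\ge1$, $\la\ge1$ and $\kappa=1+\la|\rho|$. For every $\dbar$-closed $(0,q)$ form $f$, $q\ge1$, with $\kappa^{t+1}f\in L^p(D)$ there is a solution of $\dbar u=f$ with
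\[
\|\kappa^tu\|_{L^p(D)}\lesssim\la^{-\yh}\|\kappa^{t+1}f\|_{L^p(D)},
\]
uniformly in $\la$.
\end{cor}

\begin{proof}
Take $\psi=-(tp+1-\frac p2)\log(1-\la\rho)$. By mollifying $\rho$ we see that Theorem~\ref{thm:Lp} applies with $\tau=c\la/\kappa$. It gives the estimate, even with $\kappa^{t+\yh}$ on the right.
\end{proof}

\section{Sobolev and H\"older Estimates of Solutions}\label{sec:pf}

We now prove Theorems~\ref{thm:main} and~\ref{thm:lip}. The two proofs begin with the same decomposition. Let $\Om$ be a bounded strictly pseudoconvex Lipschitz domain, and let $\var$ be a $(0,q)$ form with $q\ge1$.

The operator $\Bc=\vartheta\Nc$ satisfies $\dbar\Bc+\Bc\dbar=I$ on compactly supported currents, and locally it gains one derivative in every $X^{s,p}$. On $\Om$ define
\begin{equation}\label{eq:A}
\Ac\var=\var-\dbar\Bc\Ec\var-\Bc\Ec\dbar\var=\Bc[\dbar,\Ec]\var.
\end{equation}
The first expression shows that $\Ac$ commutes with $\dbar$ and is bounded on every $X^{s,p}(\Om)$. The second shows that $\Ac\var$ has harmonic coefficients, because $[\dbar,\Ec]\var=0$ in $\Om$.

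Cover $b\Om$ by finitely many balls $\B_\nu$, $\nu\ge1$, as in Section~\ref{sec:sp}, such that Definition~\ref{def:dom} applies with $U=4\B_\nu$. Choose $\chi_0\in C_c^\infty(\Om)$ and $\chi_\nu\in C_c^\infty(\B_\nu)$ with sum $1$ on $\Om$. By interior estimates for harmonic functions, $\chi_0\Ac$ gains any number of derivatives.

Fix $\nu\ge1$ and drop it from the notation. Let $D=\Om\cap\B$, and choose $\tilde\chi\in C_c^\infty(\B)$ equal to $1$ near $\supp\chi$. Define the following forms, which are smooth on $\overline D$:
\[
v_k(\var)=\tilde\chi\,\phi_k*(\chi\Ac\var),\qquad v_k'(\var)=\dbar\tilde\chi\wedge\phi_k*(\chi\Ac\var)+\tilde\chi\,\phi_k*(\dbar\chi\wedge\Ac\var).
\]
They satisfy
\begin{equation}\label{eq:dv}
\dbar v_k(\var)=v_k(\dbar\var)+v_k'(\var),\qquad\dbar v_k'(\var)=-v_k'(\dbar\var).
\end{equation}
For a sequence $u=(u_k)$ of forms on $D$ put
\[
[u]_s=\big\|\big(2^{ks}\|\kappa_k^Nu_k\|_{L^p(D)}\big)_k\big\|_{\ell^p},\qquad\{u\}_s=\big\|\big(2^{ks}\|\kappa_ku_k\|_{L^p(\omega_k\cap\supp\tilde\chi)}\big)_k\big\|_{\ell^p}.
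\]
Lemma~\ref{lem:ana} gives
\begin{equation}\label{eq:v}
[v(\var)]_s+[v'(\var)]_s\lesssim\|\var\|_{s,p}.
\end{equation}

Next define, on $\Om$,
\[
\Sc u=\tilde\chi\sum_k\psi_k*(\tilde\chi u_k),\qquad\Sc'u=\dbar\tilde\chi\wedge\sum_k\psi_k*(\tilde\chi u_k)+\tilde\chi\sum_k\psi_k*(\dbar\tilde\chi\wedge u_k).
\]
For $x\in\omega$, the function $\tilde\chi\,\psi_k(x-\cdot)$ lies in $C_c^\infty(D)$ and is supported in $\omega_k$. This has two consequences. First, $\dbar\Sc u=\Sc\dbar u+\Sc'u$ term by term. Second, we may replace $u_k$ by $\mathbf 1_{\omega_k}u_k$, so Lemma~\ref{lem:syn} gives
\begin{equation}\label{eq:S}
\|\Sc u\|_{s,p}+\|\Sc'u\|_{s,p}\lesssim\{u\}_s.
\end{equation}
By \eqref{eq:calderon},
\[
\Rc^0\var:=\chi\Ac\var-\Sc v(\var)=\tilde\chi\sum_k\psi_k*\big((1-\tilde\chi^2)\,\phi_k*(\chi\Ac\var)\big).
\]
Lemma~\ref{lem:syn} and the last part of Lemma~\ref{lem:ana} show that $\|\Rc^0\var\|_{s+1,p}\lesssim\|\var\|_{s,p}$. We conclude that if $v_k(\var)=\dbar u_k+e_k$ on $D$, with $\{u\}_t$ and $\{e\}_t$ finite for some $t$, then
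\begin{equation}\label{eq:loc}
\chi\Ac\var=\dbar\Sc u+\Sc e-\Sc'u+\Rc^0\var.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:lip}]
Since $\dbar\var=0$, we have $\dbar v_k=v_k'$. The set $D$ is pseudoconvex, and $1+2^k|\rho|\approx\kappa_k$ on it. Apply Corollary~\ref{cor:Lp} twice with $\la=2^k$. First solve $\dbar e_k=v_k'$ with $t=2$, taking $e_k=0$ if $q=n$. Then solve $\dbar u_k=v_k-e_k$ with $t=1$. As $N\ge3$, \eqref{eq:v} gives
\[
\{u\}_{s+\yh}+\{e\}_{s+\yh}\lesssim\|\var\|_{s,p}.
\]
Sum \eqref{eq:loc} over $\nu$, and use \eqref{eq:A} and \eqref{eq:S}. We obtain
\[
\var=\dbar u^{(1)}+\var^{(1)},\qquad\|u^{(1)}\|_{s+\yh,p}+\|\var^{(1)}\|_{s+\yh,p}\lesssim\|\var\|_{s,p}.
\]
The form $\var^{(1)}$ is $\dbar$-closed, so this step can be repeated. Fix a positive integer $l>s+\yh$. By the Sobolev embedding theorem, after finitely many steps the remainder lies in $\Lambda^{l+n+3}(\Om)$. Proposition~\ref{prop:loss} then gives it a solution in $\Lambda^l(\Om)\subset H^{s+\yh,p}(\Om)$. Each step comes with a norm estimate, and the theorem follows.
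\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Step 1: a parametrix.} Add the quadratic defining function of $\B$ to the $C^{1,1}$ functions that define $\Om$ in $4\B$. Then $D$ is as in Section~\ref{sec:ker}, with $\B'=2\B$ and $\B''=3\B$. On $D\cap\supp\tilde\chi$ we have $\min_j|\rho_j|\approx\delta$. So for smooth forms $f_k$ supported in $\supp\tilde\chi$, Theorem~\ref{thm:ker} with $\la=2^k$ gives
\begin{equation}\label{eq:K}
\{\Kc f\}_{s+\yh}\lesssim[f]_s+[\dbar f]_{s-\yh}.
\end{equation}
If the boundary is $C^{1,1}$, the last term is absent.

By \eqref{eq:kop} and \eqref{eq:dv}, we can use \eqref{eq:loc} with $u_k=\Kc v_k(\var)$ and $e_k=\Kc v_k(\dbar\var)+\Kc v_k'(\var)$. Thus
\begin{equation}\label{eq:param}
\var=\dbar\Hc'\var+\Hc'\dbar\var+\Rc\var,
\end{equation}
where
\[
\Hc'\var=\Bc\Ec\var+\sum_\nu\Sc\Kc v(\var),\qquad\Rc\var=\chi_0\Ac\var+\sum_\nu\big(\Sc\Kc v'(\var)-\Sc'\Kc v(\var)+\Rc^0\var\big).
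\]
These operators do not depend on $s$ or $p$.

Let $Y^{s,p}$ be the Banach space of sums of forms of degrees $1,\dots,n$ with norm $\|\var\|_{s,p}+\|\dbar\var\|_{s-\yh,p}$. By \eqref{eq:dv}, \eqref{eq:v}, \eqref{eq:S} and \eqref{eq:K}, both $\Hc'$ and $\Rc$ map $Y^{s,p}$ boundedly to $X^{s+\yh,p}(\Om)$. It follows from \eqref{eq:param} that $\dbar\Rc=\Rc\dbar$. Since $\dbar$ maps $Y^{s,p}$ to $Y^{s-\yh,p}$, we conclude that $\Rc:Y^{s,p}\to Y^{s+\yh,p}$ is bounded.

\emph{Step 2: removing the remainder.} Here we follow \cite[Section 2]{Yao}. The union of the spaces $Y^{s,2}$ consists of all forms of positive degree with coefficients in $\Ss'(\Om)$, and $\Rc$ is compact on each $Y^{s,2}$. Let $\Zc=\bigcup_l\ker(I-\Rc)^l$. Because $\Rc$ gains derivatives, $\Zc$ lies in every $Y^{s,p}$. By the Riesz theory of compact operators, $d=\dim\Zc$ is finite,
\[
Y^{s,2}=\Zc\oplus(I-\Rc)^dY^{s,2},
\]
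and $I-\Rc$ is invertible on the second summand. The projections $\Pi$ onto $\Zc$ agree for different $s$. The range and kernel of $\Pi$ are graded and invariant under $\dbar$. So $\Pi$ preserves degrees and commutes with $\dbar$.

Let $\Rc'=\Rc-\Pi$. It maps $Y^{s,p}$ to $Y^{s+\yh,p}$. The operator $I-\Rc'$ is unipotent on $\Zc$, so it is invertible on each $Y^{s,2}$. Its inverse $\Gc$ commutes with $\dbar$ and satisfies
\[
\Gc=\sum_{i<l}(\Rc')^i+\Gc(\Rc')^l.
\]
Given $s$ and $p$, choose $t$ and then $l$ so that $Y^{s+l/2,p}\subset Y^{t,2}\subset Y^{s,p}$. This shows that $\Gc$ is bounded on $Y^{s,p}$.

Choose a graded splitting $\Zc=\dbar\Zc\oplus\Zc'\oplus\Zc''$, in which the first two summands make up the $\dbar$-closed forms of $\Zc$. Define $T$ to be the inverse of $\dbar:\Zc''\to\dbar\Zc$ on $\dbar\Zc$, the operator of Proposition~\ref{prop:loss} on $\Zc'$, and zero on $\Zc''$. Then $T$ takes values in $C^\infty(\overline\Om)$, and $\dbar T+T\dbar=I$ on $\Zc$. By \eqref{eq:param},
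\[
\dbar(\Hc'+T\Pi)+(\Hc'+T\Pi)\dbar=I-\Rc'.
\]
Therefore $\Hc=(\Hc'+T\Pi)\Gc$ satisfies the homotopy formula and \eqref{eq:main}.

If the boundary is $C^{1,1}$, then $\Hc'$ and $\Rc'$ map $X^{s,p}(\Om)$ to $X^{s+\yh,p}(\Om)$. The same argument shows that $\Gc$ is bounded on $X^{s,p}(\Om)$, so the last term of \eqref{eq:main} is not needed. The statement on bounded forms is the case $s=0$, $p=\infty$.
\end{proof}

\section{Failure of the $\yh$ Estimate for $p>2$}\label{sec:ex}

We prove Theorem~\ref{thm:ex} by making a sequence of small dents in the unit ball. After rescaling, each dent produces a subharmonic weight for which the $L^p$ estimate for $\dbar$ has a large constant. Obstructions coming from such weights in one variable were found in \cite{FS91,Ber93}.

Let $\psi\in C_c^\infty(\C^n)$ be real and let $\la$ be large. With $\mathbf e=(0,\dots,0,1)$ and $z_n=x_n+iy_n$, put
\begin{equation}\label{eq:r}
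Z=\sqrt\la\,(z-\mathbf e),\qquad r=\la(|z|^2-1)+\psi(Z)=2\la(x_n-1)+|Z|^2+\psi(Z).
\end{equation}
Let $H=\{\RE Z_n=0\}$ and $d=n+\yh$. We use the Besov norm $\|G\|_{\Bs^t_{p1}}=\sum_k2^{kt}\|\Delta_kG\|_{L^p}$. It satisfies
\begin{equation}\label{eq:besov}
\|G\|_{X^{t,p}}\lesssim\|G\|_{\Bs^t_{p1}},\qquad\Big|\int uG\Big|\lesssim\|u\|_{X^{t,p}}\|G\|_{\Bs^{-t}_{p'1}}.
\end{equation}

\begin{lemma}\label{lem:packet}
Let $t\in\R$, $1\le p\le\infty$, $h\in\Ss(\R)$ and $A\in\Ss(\C^n)$. Let $G=e^{\pm2i\la y_n}h(r)A(Z)$. Then
\[
\limsup_{\la\to\infty}\la^{\frac dp-t}\|G\|_{\Bs^t_{p1}}\le C\|A\|_{L^p(H)},
\]
where $C$ does not depend on $\psi$ or $A$.
\end{lemma}

\begin{proof}
Use the coordinates $r_0=2\la(x_n-1)$, $Z_1,\dots,Z_{n-1}$, $\IM Z_n$. The Jacobian is $\yh\la^{-d}$, and $\RE Z_n=r_0/(2\sqrt\la)$ tends to $0$. In these coordinates $h(r)A(Z)$ decreases rapidly, uniformly in $\la$, and converges locally uniformly. Hence
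\[
\la^{d/p}\|G\|_{L^p}\to2^{-1/p}\|h\|_{L^p}\|A\|_{L^p(H)}.
\]
A derivative that falls on the exponential or on $r_0$ gives a factor of size $2\la$ and does not change $A$. A derivative that falls on $Z$ gives $\sqrt\la$ times a sum of functions of the same type as $G$. So for every integer $L\ge0$,
\[
\limsup_{\la\to\infty}\la^{\frac dp-L}\|\nabla^LG\|_{L^p}\le C_{L,h}\|A\|_{L^p(H)},\qquad\|(\partial_{y_n}\mp2i\la)^LG\|_{L^p}=O(\la^{\frac L2-\frac dp}).
\]
For $2^k>\la/4$ we use $\|\Delta_kG\|_{L^p}\lesssim2^{-kL}\|\nabla^LG\|_{L^p}$. For $2^k\le\la/4$ we use
\[
\|\Delta_kG\|_{L^p}\lesssim\la^{-L}\|(\partial_{y_n}\mp2i\la)^LG\|_{L^p}.
\]
This holds because the one-dimensional multiplier $(i\xi\mp2i\la)^{-L}$, cut off smoothly to $|\xi|\le\la$, has a kernel of $L^1$ norm $C\la^{-L}$. Take $L>4|t|+2$ and sum over $k$. The terms with $2^k\le\la/4$ do not contribute to the limit.
\end{proof}

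\begin{proof}[Proof of Theorem~\ref{thm:ex}]
\emph{Step 1: the weights.} Fix $\theta\in C_c^\infty(\{|\zeta|<2\})$ on $\C$, with $0\le\theta\le1$ and $\theta=1$ for $|\zeta|\le1$. Fix $F_0\in C_c^\infty(\{|\zeta|<\yh\})$ with $\int F_0=1$. For rational $c,\ve\in(0,1)$ and an integer $M\ge1$, let $P(\zeta)=\zeta^M-2^{-M}$ and
\[
\psi_0=\frac c2\log\Big(1+\frac{|P|^2}{\ve^2}\Big),\qquad F=\ve^{-c}PF_0,\qquad\alpha=\ve^c\,\theta\,\frac{1-\theta(P/\ve)}P.
\]
The function $\psi_0\ge0$ is smooth and subharmonic, with bounded gradient and logarithmic growth. Also $|F|e^{-\psi_0}\le|P|^{1-c}|F_0|\lesssim2^{-M(1-c)}$.

On $\C^n$ put $\psi(Z)=\theta(|Z|/R)\psi_0(Z_1)$. We choose $R=R(c,M,\ve)\ge2\sqrt n$ so large that $\psi+\yh|Z|^2$ is plurisubharmonic and
\begin{equation}\label{eq:F}
|F(Z_1)|e^{-|Z|^2-\psi(Z)}\le C2^{-M(1-c)}e^{-|Z|^2/2},
\end{equation}
with $C$ depending only on $F_0$. The first condition can be met because the cutoff changes the Levi form by $O(1/R)$. For the second, note that $\psi=\psi_0(Z_1)$ when $|Z|\le R$, and that the Gaussian is small when $|Z|>R$.

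Suppose that $2<p\le\infty$ and $c>2/p$. For $\ve$ small enough, depending on $p,c,M$, we have
\begin{equation}\label{eq:alpha}
\int_\C F\alpha=1,\qquad\|e^{\psi_0}\partial_{\bar\zeta}\alpha\|_{L^{p'}(\C)}\le C,
\end{equation}
with $C$ depending only on $\theta$. The equality holds because $P\ne0$ on $\supp F_0$. For the inequality, note that $\partial_{\bar\zeta}\alpha$ is supported in two sets. On $\{1\le|\zeta|\le2\}$ we have $e^{\psi_0}|\partial_{\bar\zeta}\alpha|\lesssim|P|^{c-1}\lesssim1$. The set $\{\ve\le|P|\le2\ve\}$ has area $O_M(\ve^2)$, and there $e^{\psi_0}|\partial_{\bar\zeta}\alpha|=O_M(\ve^{c-2})$. So it contributes $O_M(\ve^{c-2/p})$ to the norm.

\emph{Step 2: the domain.} List the countably many functions $\psi$ in a sequence $(\psi^{(i)})_{i\ge1}$ in which each occurs infinitely often. Take disjoint closed balls $\B_i$, centered at points $\mathbf e_i$ of the unit sphere and shrinking to a single point. Let $U_i$ be unitary with $U_i\mathbf e_i=\mathbf e$, and set
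\[
\beta_i(z)=\la_i^{-1}\psi^{(i)}\big(\sqrt{\la_i}\,(U_iz-\mathbf e)\big),\qquad\rho=|z|^2-1+\sum_i\beta_i.
\]
We have $|\nabla\beta_i(z)-\nabla\beta_i(z')|\le C_i\min(|z-z'|,\la_i^{-1/2})$, with $C_i$ independent of $\la_i$. Choose $\la_i\ge i$ so large that the ball $\sqrt{\la_i}|z-\mathbf e_i|\le2R_i$ lies in $\B_i$, where $R_i$ is the radius belonging to $\psi^{(i)}$, and that
\[
\|\beta_i\|_{C^1}\le2^{-i-2},\qquad|\nabla\beta_i(z)-\nabla\beta_i(z')|\le2^{-i}\mu(|z-z'|).
\]
The last condition can be met because $\mu$ is nondecreasing and $\mu(t)/t\to\infty$. Then $\rho$ has the stated regularity, and $\rho-\yh|z|^2$ is plurisubharmonic. Moreover $\rho<0$ for $|z|\le\yh$, and the radial derivative of $\rho$ is positive for $|z|\ge\yh$. So $\Om=\{\rho<0\}$ is a bounded domain with defining function $\rho$.

\emph{Step 3: the contradiction.} Fix $s$ and $p>2$. Suppose that every $\dbar$-closed $(0,1)$ form $\var\in X^{s,p}(\Om)$ has a solution $u\in X^{s+\yh,p}(\Om)$. By the open mapping theorem we can choose it with $\|u\|_{s+\yh,p}\le C_0\|\var\|_{s,p}$.

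Fix a rational $c\in(2/p,1)$. Given $M$, choose $\ve$ so that \eqref{eq:alpha} holds. Let $i\to\infty$ through the indices for which $\psi^{(i)}$ is the corresponding function $\psi$. For each such $i$ we rotate by $U_i$ and use \eqref{eq:r} with $\la=\la_i$. Since all $\beta_j\ge0$, we have $r\le\la\rho$, with equality for $|Z|\le2R$. The estimates below hold for all large $i$, with implied constants independent of $M$ and $\ve$.

Consider the entire function
\[
E=e^{2\la(z_n-1)}=e^{2i\la y_n}e^re^{-|Z|^2-\psi(Z)}
\]
and the $\dbar$-closed form $\var=E\,F(Z_1)\,d\bar z_1$. On $\Om$ we have $r<0$, so $e^r$ can be replaced there by $h(r)$ for a fixed Schwartz function $h$. By Lemma~\ref{lem:packet}, \eqref{eq:besov} and \eqref{eq:F}, the solution satisfies
\begin{equation}\label{eq:u}
\|u\|_{s+\yh,p}\lesssim C_0\,2^{-M(1-c)}\la^{s-\frac dp}.
\end{equation}

Fix $h_1\in C_c^\infty((-2,-1))$ with integral $1$, and put
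\[
A(Z)=\alpha(Z_1)\prod_{j\ge2}\theta(Z_j),\qquad g=E^{-1}h_1(r)A(Z)\in C_c^\infty(\Om).
\]
Near $\supp g$ the vector field $\bar L=\rho_{\bar z_n}\partial_{\bar z_1}-\rho_{\bar z_1}\partial_{\bar z_n}$ is smooth and divergence free, and it annihilates $E$ and $r$. Its coefficients are
\[
\rho_{\bar z_n}=1+\la^{-\yh}(Z_n+\psi_{\bar Z_n}),\qquad\rho_{\bar z_1}=\la^{-\yh}(Z_1+\psi_{\bar Z_1}).
\]
Therefore
\[
\bar Lg=\la^\yh e^{-2i\la y_n}\,e^{-r}h_1(r)\,e^{|Z|^2+\psi}\big(A_{\bar Z_1}+\la^{-\yh}A'\big),
\]
where $A'(Z)\in C_c^\infty$ does not depend on $\la$. Lemma~\ref{lem:packet} and \eqref{eq:alpha} give
\begin{equation}\label{eq:Lg}
\|\bar Lg\|_{\Bs^{-s-1/2}_{p'1}}\lesssim\la^{-s-\frac d{p'}}.
\end{equation}

On the other hand $\bar Lu=\rho_{\bar z_n}EF(Z_1)$. In the coordinates used in Lemma~\ref{lem:packet} we get
\[
-\la^d\int u\,\bar Lg=\la^d\int\rho_{\bar z_n}h_1(r)F(Z_1)A(Z)\,dV(z)\longrightarrow\yh\int_HF(Z_1)A(Z).
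\]
By \eqref{eq:alpha} the limit is a positive number depending only on $n$ and $\theta$. Comparing this with \eqref{eq:besov}, \eqref{eq:u} and \eqref{eq:Lg}, we find $1\lesssim C_02^{-M(1-c)}$. This is false for large $M$.
\end{proof}

\appendix
\section{Solvability with a loss of derivatives}

The following statement was used in Section~\ref{sec:pf}. The method is that of Dufresnoy \cite{Duf79}. We give the proof because our defining functions are only local.

\begin{prop}\label{prop:loss}
Let $\Om$ be a bounded strictly pseudoconvex Lipschitz domain and let $q\ge1$. There is a linear solution operator for $\dbar$ on $\dbar$-closed $(0,q)$ forms which is bounded from $\Lambda^{l+n+3}(\Om)$ to $\Lambda^l(\Om)$ for every integer $l\ge1$.
\end{prop}

\begin{proof}
We first construct pseudoconvex neighborhoods of $\overline\Om$. Let $\B_\nu$ be the balls of Section~\ref{sec:pf}, with local defining functions $\rho_\nu$. We have $C^{-1}\delta\le|\rho_\nu|\le C\delta$ on $4\B_\nu$. Choose smooth functions $a_\nu\ge1$ with $a_\nu=1$ on $\B_\nu$ and $a_\nu=2C^2$ near $b(2\B_\nu)$. For small $\ve>0$ set
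\[
\Om^\ve=\Big(\Om\cup\bigcup_\nu\B_\nu\Big)\setminus\bigcup_\nu\{z\in\overline{2\B_\nu}:\rho_\nu(z)\ge\ve a_\nu(z)\}.
\]
These sets are open and increase with $\ve$, and
\[
\{\dist(\cdot,\Om)<\ve/C\}\subset\Om^\ve\subset\{\dist(\cdot,\Om)<C\ve\}.
\]
On $\overline{\Om^\ve}\cap4\B_\nu$ we have $\rho_\nu\le C^2\ve$, so the $\nu$th constraint is inactive near $b(2\B_\nu)$. Thus near each of its boundary points $\Om^\ve$ is a finite intersection of sets $\{\rho_\nu-\ve a_\nu<0\}$. These functions are plurisubharmonic for small $\ve$, so $\Om^\ve$ is pseudoconvex. Write $\Om_k=\Om^{2^{-k}}$ for $k\ge k_0$.

Let $\var$ be $\dbar$-closed with $\|\var\|_{\Lambda^{l+n+3}(\Om)}\le1$, and let $f=\Ec\var$. The form $\dbar f$ is of class $C^{l+n+1}$ and vanishes on $\Om$. Hence it is $O(2^{-k(l+n+1)})$ on $\Om_k$. Using H\"ormander's theorem, take the $L^2$-minimal solutions of
\[
\dbar e_k=\dbar f\ \text{ on }\Om_k,\qquad\dbar u_{k_0}=f-e_{k_0}\ \text{ on }\Om_{k_0},\qquad\dbar u_k=e_{k-1}-e_k\ \text{ on }\Om_k\quad(k>k_0).
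\]
The $L^2(\Om_k)$ norms of $e_k$ and $u_k$ are $O(2^{-k(l+n+1)})$. By minimality, $\vartheta e_k=0$ and $\vartheta u_k=0$. Therefore $-\frac14\Delta u_{k_0}=\vartheta f$, and $u_k$ is harmonic for $k>k_0$. Interior estimates and a cutoff at scale $2^{-k}$ give $\|u_k\|_{\Lambda^l(\Om)}\lesssim2^{-k}$. So $u=\sum_ku_k$ converges in $\Lambda^l(\Om)$, and $\dbar u=\lim_k(f-e_k)=\var$ on $\Om$. The construction is linear and does not depend on $l$.
\end{proof}

\end{document}
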